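\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CC}{\mathbb C}
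\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\hh}{\mathsf h}

\title[Totaro's conjecture for all spin groups]{The Chow ring of $B\!\Spin(n)$:\\ Totaro's conjecture for all spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C15, 14E08, 20G15, 55N22, 55R40}

\begin{document}

\begin{abstract}
For every $n$, we prove that the complex cobordism of $B\!\Spin(n)$ is
concentrated in even degrees and that Totaro's cycle map
$\CH^*B\!\Spin(n)\to MU^*(B\!\Spin(n))\widehat\otimes_{MU^*}\Z$ is an
isomorphism. Over any field of characteristic not $2$, the Chow ring is
finitely generated and is unchanged by field extensions. Moreover,
$B\!\Spin(n)$ is mixed Tate and is $\ell$-retract rational for every prime
$\ell$. Analogous results hold for all extraspecial $p$-groups. The proofs use
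divided difference operators for the finite symplectic group $\Sp_{2m}(\F_p)$
in place of the Weyl group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and previous results}
For a complex linear algebraic group $G$, Totaro \cite{T1} defined the Chow
ring $\CH^*BG$ and a cycle map
\begin{equation}\label{eq:totaro}
 \CH^*BG\longrightarrow MU^*(BG)\widehat\otimes_{MU^*}\Z .
\end{equation}
He conjectured that it is an isomorphism whenever $MU^*(BG)$ is concentrated in
even degrees. Both evenness and the conjecture hold for many classical groups.
For spin groups, to my knowledge, the best previous results are the following.

\begin{itemize}
\item The ring $\CH^*B\!\Spin(n)$ has been computed for $n\le8$. The cases
$n=7,8$ are due to Guillot \cite{Gu} and Molina Rojas \cite{Mo}.
\item Its quotient by torsion is the \emph{characteristic image}, the image of
restriction to a maximal torus. Karpenko \cite{Ka} determined it for
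$n=7,8,9,11,12$, and modulo $2$ for $n=13$. Baek determined it for $n=10$
\cite{B1}. For general $n$, Steenrod operations give restrictions on it
\cite{Ka,B2}.
\item Evenness of cobordism was conjectured by Kono and Yagita, who verified it
for spin groups of small rank \cite{KY}. For the closely related extraspecial
groups it was known in order $p^3$, in order $32$, and for $p_+^{1+4}$; see
\cite{SY,Sch,Y}.
\item Over $\CC$, the space $B\!\Spin(n)$ is stably rational for $n\le14$; see
\cite{M2}. Merkurjev conjectured that this fails for $n\ge15$
\cite[Conjecture~4.5]{M1}. Pirisi and Talpo \cite{PT} likewise expected its
motivic class to be anomalous for $n\geq 15$.
\end{itemize}

None of these properties is formal. There are finite groups with Morava
$K$-theory in odd degrees \cite{Kr}. There are also finite groups whose Chow
rings depend on the base field and are not finitely generated over some fields
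\cite[\S3]{T3}.

\subsection{Results}
In this paper a \emph{diagonalizable} group over a field $k$ is a finite product
of copies of $\Gm$ and of groups $\mu_a$ with $a$ invertible in $k$. Call a
$k$-group \emph{admissible} if it is the product of a diagonalizable group and
one of the following:
\begin{itemize}
\item the split spin group $\Spin(n)$ or special Clifford group $\Gamma^+(n)$,
for any $n\ge1$, where $\operatorname{char}k\ne2$;
\item any extraspecial $p$-group, where $k$ contains a primitive $p^2$-th root
of unity;
\item a Heisenberg group $H_m$ (Section~\ref{sec:frames}), where $k$ contains a
primitive $p$-th root of unity.
\end{itemize}
We write $\Omega^*$ for algebraic cobordism \cite{LM}.

\begin{mainthm}\label{thm:A}
Let $G$ be an admissible group over a field $k\subset\CC$.
\begin{enumerate}
\item $MU^*(BG)$ is concentrated in even degrees. So is the Morava $K$-theory
$K(h)^*(BG)$, at every prime and every height $h\ge1$.
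\item The map $\Omega^d(BG)\to MU^{2d}(BG)$ is an isomorphism for all $d$.
\item Totaro's map \eqref{eq:totaro} is an isomorphism.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thm:B}
Let $G\subset\GL_r$ be an admissible group over a field $k$ of exponential
characteristic $e$.
\begin{enumerate}
\item $\CH^*BG$ is a finite module over $\Z[c_1,\dots,c_r]$. In particular, it
is a finitely generated ring.
\item With coefficients in $\Z[1/e]$, the motives of $BG$ and $\GL_r/G$ are
mixed Tate, and $\CH^*BG\otimes\CH_*Y\to\CH_*(BG\times Y)$ is an isomorphism for
every separated $k$-scheme $Y$ of finite type.
\item For $G=\Spin(n)$, the map $\CH^*BG\to\CH^*BG_K$ is an isomorphism, with
integer coefficients, for every field extension $K/k$.
\end{enumerate}
\end{mainthm}

Theorems \ref{thm:A}(3) and \ref{thm:B}(3) immediately give the following
answer, in every rank, to the question of which characteristic classes are
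algebraic.

\begin{corollary}
A class in $H^*(B\!\Spin(n);\Z)$ is algebraic if and only if it lifts to complex
cobordism. Over any field of characteristic zero, $\CH^*B\!\Spin(n)$ modulo
torsion is the image of $MU^*(B\!\Spin(n))\to H^*(BT;\Z)$, where $T$ is a maximal
torus.
\end{corollary}

Let $\ell$ be a prime. Following Merkurjev \cite{M3}, a variety $Z$ is
\emph{$\ell$-retract rational} if there is a dominant morphism $R\to Z$, with $R$
open in an affine space, such that every nonempty open subset of the generic
fibre has a closed point of degree prime to $\ell$.

\begin{mainthm}\label{thm:C}
Let $G\subset\GL_r$ be an admissible group over a field $k$. Then $BG$, that is,
the variety $\GL_r/G$, is $\ell$-retract rational for every prime $\ell$. In
particular, $B\!\Spin(n)$ is $2$-retract rational for all $n$.
\end{mainthm}

In characteristic zero, Theorem~\ref{thm:B} and \cite[Theorem~2.1,
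Corollary~2.2]{T3} also show that smooth projective models of $\GL_r/\Spin(n)$
are universally $\CH_0$-trivial and have trivial unramified cohomology. So
neither of these obstructions can prove Merkurjev's conjecture. We do not decide
whether $B\!\Spin(n)$ is stably rational or retract rational. Nor do we give a
presentation of its Chow ring by generators and relations.

\subsection{Method}
Baek \cite{B1} computes push-forwards along Bott--Samelson towers using
Demazure's operators \cite{De} for the Weyl group. We use operators of the same
kind for a much larger reflection group.

A stratification reduces $\Spin(n)$ to the Heisenberg groups $H_m$, which are
central extensions of $\F_p^{2m}$ by $\Gm$ (here $p=2$). For each transvection in
$\Sp_{2m}(\F_p)$, the stack $BH_m$ is open in a projective bundle whose boundary
involves only $H_{m-1}$. By induction, the obstruction to our theorems therefore
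has an annihilator that is stable under the divided differences of all
transvections. A relation among Chern classes puts the $p^m$-th powers of linear
forms in this annihilator. Dickson's theorem then forces it to be the unit ideal.

The link between spin groups and extraspecial groups goes back to Quillen
\cite{Q}, and our reduction resembles that of \cite{PT}. Ideals stable under
divided differences were studied by Kac and Peterson \cite{KP}. The use of towers
of projective bundles of Kummer elements, with a degree count modulo $p$, is
inspired by Rost's chain lemma \cite{HW}.

\section{An algebraic lemma}

Fix a prime $p$ and an integer $m\ge1$, and put $N=p^m$. Let $V$ be a symplectic
space of dimension $2m$ over $\F_p$, and let $S=\Sym(V)$. For $0\ne v\in V$, the
transvection $\tau_v(u)=u+\langle v,u\rangle v$ acts on $S$. These transvections
generate $\Sp(V)$.

\begin{lemma}\label{lem:key}
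Let $I\subset S$ be a homogeneous ideal such that
\begin{enumerate}
\item $u^N\in I$ for all $u\in V$;
\item for each $v\ne0$, the ideal $I$ is generated by $\tau_v$-invariant
elements.
\end{enumerate}
Then $I=S$.
\end{lemma}

\begin{proof}
Put $\partial_vf=(\tau_vf-f)/v$. This operator lowers degree by one and is linear
over the $\tau_v$-invariants. By (2), it preserves $I$. If
$\langle v,u\rangle=1$, then $\partial_v(u^N)=v^{N-1}$. Hence $v^{N-1}\in I$.

Let $J=\bigcap_\Pi\Pi S$, where $\Pi$ runs over the Lagrangian subspaces of $V$.
This homogeneous ideal is stable under $\Sp(V)$. It does not contain $v^{N-1}$,
since some Lagrangian does not contain $v$. Choose a homogeneous
$f\in I\smallsetminus J$ of least degree $d$. Then $d\le N-1$, and it suffices to
show that $d=0$.

By minimality, $\partial_vf\in J$ for every $v\neq0$. Hence
$\tau_vf\equiv f\pmod J$, so the class of $f$ in $S/J$ is $\Sp(V)$-invariant.
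Choose $\Pi$ such that the image $\bar f$ of $f$ in $S/\Pi S=\Sym(V/\Pi)$ is
nonzero. The stabilizer of $\Pi$ in $\Sp(V)$ maps onto $\GL(V/\Pi)$, so $\bar f$
is $\GL(V/\Pi)$-invariant.

For $0\neq v\in\Pi$, the transvection $\tau_v$ is the identity on $\Pi$ and on
$V/\Pi$. Thus $\partial_v$ induces on $\Sym(V/\Pi)$ the derivation
$u\mapsto\langle v,u\rangle$. These derivations kill $\bar f$. They include all
partial derivatives, because $\Pi$ is dual to $V/\Pi$. So $\bar f=g^p$, where $g$
is nonzero and $\GL(V/\Pi)$-invariant.

By Dickson's theorem \cite{Di}, the invariant ring of $\GL_m(\F_p)$ is generated
in the degrees $p^m-p^i$, $0\le i<m$. If $d>0$, it follows that
$d\ge p(p^m-p^{m-1})\ge N$. This contradicts $d\le N-1$.
\end{proof}

If $I$ is stable under $\Sp(V)$, it is enough to check (2) for one vector $v$.

\section{Heisenberg groups and frames}\label{sec:frames}

Assume that $k$ contains a primitive $p$-th root of unity $\zeta$. On the space
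$k^p$ with basis $(\delta_j)_{j\in\Z/p}$, define $z\delta_j=\zeta^j\delta_j$ and
$x\delta_j=\delta_{j+1}$. Let $D=(k^p)^{\otimes m}$, of dimension $N$, and let
$z_i,x_i$ act as $z,x$ on the $i$-th factor. Then
\begin{equation}\label{eq:rel}
 z_i^p=x_i^p=1,\qquad z_ix_i=\zeta x_iz_i,\qquad
 \text{generators with different indices commute.}
\end{equation}
These relations present the algebra $\End(D)$. The \emph{Heisenberg group}
$H_m\subset\GL(D)$ is generated by the scalars and the $z_i,x_i$. We put
$H_0=\Gm$.

The commutator makes $V=H_m/\Gm$ a symplectic space over $\F_p$. The images
$v_i,w_i$ of $z_i,x_i$ form a symplectic basis. From now on we write $v=v_1$ and
$w=w_1$.

\subsection{The symplectic symmetry}
A \emph{frame} over a field $K\supset k$ is a family $(L_u)_{u\in V}$ of lines in
$\End(D_K)$, each spanned by an invertible element, such that
\[
 L_uL_{u'}=L_{u+u'},\qquad
 ab=\zeta^{\langle u,u'\rangle}ba\quad(a\in L_u,\ b\in L_{u'}).
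\]
The cosets of $\Gm$ in $H_m$ span the \emph{standard frame}.

Over $\bar k$, the lines $L_{v_i},L_{w_i}$ of any frame have generators
satisfying \eqref{eq:rel}. By the Skolem--Noether theorem, all frames over
$\bar k$ are therefore conjugate under $\GL(D)$.

The scheme-theoretic stabilizer of the standard frame is $H_m$. Indeed, a point
of the stabilizer over a connected base multiplies each $z_i$ and $x_i$ by a
power of $\zeta$. After multiplication by an element of $H_m$, it centralizes
$\End(D)$ and is a scalar.

So $X=\GL(D)/H_m$ is the variety of all frames, a locally closed subvariety of
$\prod_{u\in V}\PP(\End D)$. The group $\Sp(V)$ acts on $X$ by relabelling the
lines, and this action commutes with $\GL(D)$. Hence $\Sp(V)$ acts on the stack
$BH_m=[X/\GL(D)]$. This stack carries the vector bundle $D$ and the line bundles
$L_u$. Relabelling preserves $D$ and permutes the $L_u$. Multiplication and
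evaluation give isomorphisms
\begin{equation}\label{eq:bundles}
 L_u\otimes L_{u'}\cong L_{u+u'},\qquad L_u\otimes D\cong D .
\end{equation}

\subsection{A projective bundle}
Let $T_1=k[z_1]^\times\cong\Gm^p$ be the torus of diagonal matrices in the first
tensor factor. Let $H_{m-1}$ act on the other factors. Put
\[
 H'=T_1H_m=(T_1H_{m-1})\rtimes\langle x_1\rangle,\qquad
 W=k[z_1]\,x_1\subset\End(D).
\]
The group $H'$ acts by conjugation on the $p$-dimensional space $W$. Projective
spaces and bundles will always parametrize lines.

Call a character of an algebraic group \emph{regular} if it is nontrivial on some
central subgroup isomorphic to $\Gm$.

\begin{proposition}\label{prop:orbits}
The group $H'$ has finitely many orbits on $\PP(W)$.
\begin{enumerate}
\item The invertible elements form the open orbit, and the stabilizer of $[x_1]$
is $H_m$.
\item Every other orbit has a $k$-point with stabilizer isomorphic to
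$H_{m-1}\times A$, with $A$ diagonalizable. The normal representation at this
point is a sum of regular characters.
\end{enumerate}
\end{proposition}

\begin{proof}
A basis of $W$ is given by the matrix units $b_j\colon\delta_j\mapsto\delta_{j+1}$
in the first factor, and $x_1=\sum b_j$. The group $H_{m-1}$ acts trivially,
$x_1$ permutes the $b_j$ cyclically, and $t\in T_1$ multiplies $b_j$ by
$t_{j+1}/t_j$. The resulting homomorphism
\[
 \psi\colon T_1\longrightarrow\Gm^p/\Gm
\]
to the dense torus of $\PP(W)$ has kernel $\Gm\times\langle z_1\rangle$. So
$\psi$ is smooth and surjective. The $H'$-orbits are thus represented by the
points $[\sum_{j\in\Sigma}b_j]$, with $\emptyset\ne\Sigma\subset\Z/p$ taken up to
translation. The case $\Sigma=\Z/p$ gives (1).

Otherwise no nonzero translation preserves $\Sigma$, since $p$ is prime. Let
$Q_\Sigma$ be the subtorus of $\Gm^p/\Gm$ fixing the point, and put
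$T_\Sigma=\psi^{-1}(Q_\Sigma)$. The stabilizer in $H'$ is
\[
 T_\Sigma H_{m-1}=\{t\in T_\Sigma:t_0=1\}\times H_{m-1}.
\]
The normal space is the sum of the coordinate directions $j\notin\Sigma$, and
$Q_\Sigma$ acts nontrivially on each of them. The split torus $T_\Sigma^\circ$
maps onto $Q_\Sigma$ and is central in the stabilizer. So these characters are
regular.
\end{proof}

Thus $\pi\colon BH_m\to BH'$ identifies $BH_m$ with an open substack of the
projective bundle $[\PP(W)/H']$. On $BH_m$ we have
\begin{equation}\label{eq:W}
 \mathcal O(-1)=L_w,\qquad \pi^*W=\bigoplus_{j=0}^{p-1}L_{w+jv}.
\end{equation}
The bundles $D$, $L_v$, and $L_{v_i},L_{w_i}$ for $i\ge2$ are pulled back from
$BH'$, because $H'$ acts on $D$ and normalizes these lines.

\section{A vanishing theorem}

The proofs of Theorems \ref{thm:A} and \ref{thm:B} use the same induction. We
carry it out once, for an abstract functor that measures the failure of the
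desired statement.

\subsection{Stacks and their approximations}
A \emph{stack} will mean a quotient $\cX=[Z/G]$, where $G\subset\GL_r$ is a smooth
linear algebraic group and $Z$ is a smooth quasi-projective $k$-scheme with a
linearized action. Let $U_i$ be the variety of surjections $k^{r+i}\to k^r$, and
put $\cX_i=(Z\times U_i)/G$. These are the usual approximations to $\cX$
\cite{T1,EG}.

Suppose that a contravariant functor $E$ on smooth quasi-projective schemes takes
torsors under vector bundles to isomorphisms. Then the tower $\{E(\cX_i)\}$, as a
pro-object, is independent of choices and functorial in $\cX$. To see this, note
that $\cX_i$ classifies $r+i$ generating sections of a vector bundle on $\cX$. A
map from a smooth affine scheme to $\cX$ therefore lifts to some $\cX_i$. Any two
lifts are joined by a chain of $\mathbb A^1$-homotopies in some $\cX_j$. By
Jouanolou's trick, it suffices to consider affine sources.

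Let $\hh^*$ be either $\CH^*$ or, in characteristic zero, $\Omega^*$. Put
$\hh^d(\cX)=\varprojlim\hh^d(\cX_i)$. The coefficient ring $\Lambda=\hh^*(\Spec k)$
is $\Z$ or the Lazard ring $\LL$. We write $+_F$ for the formal group law and
$[j]$ for formal multiplication by $j$.

\begin{definition}
A \emph{defect} is a contravariant functor $C$ from stacks to $\Z$-graded objects
of an additive category, with a natural graded action of $\hh^*(\cX)$ on
$C(\cX)$, satisfying the following conditions.
\begin{enumerate}
\item[(D1)] $C$ takes torsors under vector bundles to isomorphisms. If
$\rho\colon\PP(W)\to\cY$ is the projective bundle of a vector bundle of rank $s$,
and $\xi=c_1(\mathcal O(-1))$, then the maps $\xi^j\rho^*$ give isomorphisms
$\bigoplus_{j=0}^{s-1}C^{d-j}(\cY)\cong C^d(\PP(W))$.
\item[(D2)] $C(BT)=0$ for every split torus $T$.
\item[(D3)] Let $\cZ\subset\cX$ be a smooth closed substack with complement $\cU$,
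and suppose that $C(\cZ)=0$. Then $C(\cX)\to C(\cU)$ is an isomorphism in each of
the following cases:
\begin{enumerate}
\item[(a)] $C(\cU)=0$;
\item[(b)] $\cZ$ is the classifying stack of a group, and its normal bundle is a
sum of regular characters.
\end{enumerate}
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:vanish}
If $C$ is a defect and $G$ is admissible, then $C(BG)=0$.
\end{theorem}

The rest of this section proves the theorem. Call a group $G$ \emph{good} if
$C(BG)=0$.

\begin{lemma}\label{lem:closure}
Let $G$ be good. The kernel of a regular character of $G$ is good, provided it is
smooth. The group $U\rtimes G$ is good for every linear representation $U$ of
$G$. Diagonalizable groups are good.
\end{lemma}

\begin{proof}
For a regular character $\chi$, apply (D1) and (D3b) to the zero section of the
line bundle $[\mathbb A^1/G]$ defined by $\chi$. Its complement is $B\ker\chi$.
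The second claim holds because $BG\to B(U\rtimes G)$ is a torsor under a vector
bundle. The third follows from (D2) and the first.
\end{proof}

\subsection{Heisenberg groups}

\begin{proposition}\label{prop:heis}
The group $H_m\times A$ is good for all $m\ge0$ and all diagonalizable $A$.
\end{proposition}

\begin{proof}
We use induction on $m$. The case $m=0$ is in Lemma~\ref{lem:closure}. Let
$m\ge1$, and consider
\[
 \pi\colon\cX=B(H_m\times A)\longrightarrow\cY=B(H'\times A).
\]

\emph{Step 1: a decomposition of $C(\cX)$.}
Remove the non-open orbits from $[\PP(W)/(H'\times A)]$ one at a time, in order
of increasing dimension. By Proposition~\ref{prop:orbits}, the induction
hypothesis and (D3b), this does not change $C$. Hence (D1) and \eqref{eq:W} show
that the maps $c_1(L_w)^j\pi^*$ give isomorphisms
\begin{equation}\label{eq:free}
 \bigoplus_{j=0}^{p-1}C^{d-j}(\cY)\ \cong\ C^d(\cX).
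\end{equation}

\emph{Step 2: the annihilator.}
Let $\mathcal R$ be the graded ring spanned by the homogeneous power series over
$\Lambda$ in variables $c_1,\dots,c_N$ and $y_u$ ($u\in V$), where $\deg c_i=i$
and $\deg y_u=1$. Define graded ring homomorphisms
\begin{align*}
 \phi&\colon\mathcal R\to\hh^*(\cX), & c_i&\mapsto c_i(D), & y_u&\mapsto c_1(L_u),\\
 \epsilon&\colon\mathcal R\to S, & c_i&\mapsto0, & y_u&\mapsto u .
\end{align*}
The map $\phi$ is defined because Chern classes are nilpotent on each $\cX_i$. On
coefficients, $\epsilon$ is the augmentation $\Lambda\to\Z\to\F_p$, which makes
the formal group law additive.

Let $\mathfrak a\subset\mathcal R$ be the homogeneous ideal of elements that act as
zero on $C(\cX)$. Since $\epsilon$ is surjective, $I=\epsilon(\mathfrak a)$ is a
homogeneous ideal of $S$. It is stable under $\Sp(V)$, by the relabelling action
on $\cX$.

The universal series for $c_N(L_u\otimes D)-c_N(D)$ lies in $\ker\phi$ by
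\eqref{eq:bundles}. Its image under $\epsilon$ is $u^N$. Therefore $u^N\in I$ for
all $u\in V$.

\emph{Step 3: invariant generators.}
Let $f\in\mathfrak a$ be homogeneous. Replace each $y_u$ by the corresponding
formal linear combination of the $y_{v_i}$ and $y_{w_i}$. This changes neither
$\phi(f)$ nor $\epsilon(f)$. Put
\[
 \nu=\prod_{j=0}^{p-1}\bigl(y_w+_F[j](y_v)\bigr).
\]
Since $\nu\equiv y_w^p\pmod{y_v}$, successive approximation gives
\begin{equation}\label{eq:expand}
 f=\sum_{j=0}^{p-1}f_j\,y_w^j ,
\end{equation}
where each $f_j$ is a homogeneous series in $\nu$, $y_v$, the $c_i$, and the
$y_{v_i},y_{w_i}$ with $i\ge2$.

By \eqref{eq:W} we have $\phi(\nu)=\pi^*c_p(W)$. The other listed variables also
map to classes pulled back from $\cY$. So $\phi(f_j)=\pi^*\alpha_j$ for some
$\alpha_j\in\hh^*(\cY)$. As $f$ acts as zero, the morphism
\[
 \sum_jc_1(L_w)^j\circ\pi^*\circ\alpha_j\colon C(\cY)\to C(\cX)
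\]
is zero. By \eqref{eq:free}, each $\alpha_j$ acts as zero on $C(\cY)$. By
\eqref{eq:free} again, each $f_j$ acts as zero on $C(\cX)$. Thus
\begin{equation}\label{eq:coeff}
 f_j\in\mathfrak a\qquad(0\le j<p).
\end{equation}
Each $\epsilon(f_j)$ is a polynomial in $\prod_j(w+jv)$, $v$, and the $v_i,w_i$
with $i\ge2$. It is therefore $\tau_v$-invariant. Applying $\epsilon$ to
\eqref{eq:expand} shows that $I$ is generated by $\tau_v$-invariants.

\emph{Step 4: a unit in the annihilator.}
Lemma~\ref{lem:key} gives $I=S$. So $\mathfrak a$ contains a series of degree zero
whose constant term is prime to $p$.

Next apply \eqref{eq:coeff} to $f=[p](y_w)$, which lies in $\ker\phi$ because
$L_w^{\otimes p}$ is trivial. Comparing coefficients of the monomial $y_w$ in
\eqref{eq:expand}, we see that $f_1\in\mathfrak a$ has degree zero and constant
term $p$.

An integer combination of these two series has constant term $1$. It is a unit of
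$\mathcal R$, and hence $C(\cX)=0$.
\end{proof}

Let $G$ be an extraspecial group of order $p^{2m+1}$, and suppose that $k$
contains a primitive $p^2$-th root of unity. The central product
$(\Gm\times G)/\mu_p$ is isomorphic to $H_m$: lift a symplectic basis of $G/Z(G)$
and rescale the lifts to have order $p$. The group $G$ is the kernel of the
regular character $(t,g)\mapsto t^p$. So $G\times A$ is good by
Lemma~\ref{lem:closure}.

\subsection{Clifford and spin groups}\label{sec:spin}
Take $p=2$ and $n\ge1$. The form $q_n=\langle1,-1,1,-1,\dots\rangle$ of dimension
$n$ is split. Let $e_1,\dots,e_n$ be its orthogonal basis, so that
$e_i^2=(-1)^{i-1}$ in the Clifford algebra. There is a central extension
\[
 1\to\Gm\to\Gamma^+(n)\to\SO(q_n)\to1 .
\]
For $0\le a\le n$, let $G_{a,n}\subset\Gamma^+(n)$ be the subgroup preserving each
of the lines $ke_1,\dots,ke_a$. We prove by induction on $b=n-a$ that
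$G_{a,n}\times A$ is good for all diagonalizable $A$.

Suppose that $b\le1$. Then $G_{a,n}$ is the preimage of the diagonal matrices. It
is generated by the scalars and the elements $f_i=e_1e_{i+1}$, $1\le i<n$. These
anticommute and satisfy $f_i^2=(-1)^{i+1}$. Write $n=2m+1$ or $n=2m+2$. The
elements
\[
 z_j=f_{2j-1}f_{2j},\qquad x_j=z_1\cdots z_{j-1}f_{2j-1}\qquad(1\le j\le m)
\]
satisfy \eqref{eq:rel}. For even $n$, the remaining generator can be taken to be
$e_1\cdots e_n$, which is central and has square $1$. Hence
\begin{equation}\label{eq:diag}
 G_{n-1,n}=G_{n,n}\cong H_m\quad\text{or}\quad H_m\times\mu_2,
\end{equation}
and Proposition~\ref{prop:heis} applies.

Suppose that $b\ge2$. The group $G_{0,2}$ is a split torus, so assume
$(a,n)\ne(0,2)$. Let $W'$ be the span of $e_{a+1},\dots,e_n$. The image of
$G_{a,n}$ in the orthogonal group of $W'$ contains the special orthogonal group,
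and it is the whole orthogonal group if $a\ge1$. By Witt's theorem there are two
orbits on $\PP(W')$, namely the quadric and its complement.

The point $[e_{a+1}]$ of the complement has stabilizer $G_{a+1,n}$. The point
$[e_{n-1}+e_n]$ of the quadric has stabilizer
\[
 U\rtimes\bigl(G_{a,n-2}\cdot\Gamma^+(2)\bigr)\ \cong\ U\rtimes(G_{a,n-2}\times\Gm).
\]
Here the unipotent radical $U$ is a linear representation of dimension $b-2$. The
group $\Gamma^+(2)\cong\Gm^2$ is the special Clifford group of the plane spanned
by $e_{n-1},e_n$. It commutes with $G_{a,n-2}$ and meets it in the scalars.

By induction and Lemma~\ref{lem:closure}, the products of both stabilizers with
$A$ are good. By (D3a), $C$ vanishes on $[\PP(W')/(G_{a,n}\times A)]$. By (D1),
$G_{a,n}\times A$ is good.

In particular $\Gamma^+(n)\times A$ is good. The group $\Spin(n)$ is the kernel of
the spinor norm, which restricts to $t\mapsto t^2$ on the scalars and so is
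regular. Thus $\Spin(n)\times A$ is good. This proves
Theorem~\ref{thm:vanish}.\qed

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\subsection{Cobordism}
Let $k\subset\CC$. Topological theories are evaluated on complex points. We use
the following facts from \cite{LM}. On smooth quasi-projective schemes, $\Omega^*$
satisfies the projective bundle formula and invariance under torsors for vector
bundles. It has a right exact localization sequence, and
$\Omega^*\otimes_\LL\Z=\CH^*$. There is a morphism of oriented theories
$\cl\colon\Omega^*\to MU^{2*}$, which is an isomorphism on $\Spec k$.

We also use two theorems of Landweber.
\begin{enumerate}
\item[(L1)] For a complex linear algebraic group $G$, the towers
$\{MU^d((BG)_i)\}$ satisfy the Mittag-Leffler condition and have limit $MU^d(BG)$;
see \cite[Lemma~2.2]{T1}.
\item[(L2)] For a finite complex $B$, the $MU^*$-module $MU^*(B)$ has a finite
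filtration whose quotients are shifts of $MU^*$ or of the domains
$MU^*/(\ell,v_1,\dots,v_{h-1})$, for primes $\ell$ and integers $h\geq1$
\cite{La}. Here the $v_i$ are the usual coefficients of the $\ell$-series.
\end{enumerate}
Fix a Morava $K$-theory $K(h)$, and let $E$ denote either $MU$ or $K(h)$. Both are
$MU$-module spectra. The analogue of (L1) holds for $K(h)$, because the groups in
the towers are finite. Write $\mathbf E^d(\cX)$ for the tower $\{E^d(\cX_i)\}$,
viewed in the abelian category of pro-abelian groups.

\begin{lemma}\label{lem:euler}
If $\chi$ is a regular character of a group $G$, then multiplication by
$c_1(\chi)$ is a monomorphism $\mathbf E^d(BG)\to\mathbf E^{d+2}(BG)$.
\end{lemma}

\begin{proof}
Consider the Gysin sequences of the $\Gm$-bundles $U_i/\ker\chi\to U_i/G$. They
show that the tower of kernels is a quotient of $\mathbf E^{d+1}(B\ker\chi)$. It is
therefore Mittag-Leffler, and it suffices to show that its limit is zero.

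Let $\alpha\in E^d(BG)$ satisfy $c_1(\chi)\alpha=0$. Choose a central
$\Gm\subset G$ on which $\chi(t)=t^a$, with $a\ne0$. Let $\mu\colon\Gm\times G\to G$
be the multiplication homomorphism. For a finite subcomplex $B\subset BG$, we have
\[
 \bigl([a](\xi)+_Fc_1(\chi)\bigr)\,\mu^*\alpha=0
 \quad\text{in}\quad E^*(\CC\PP^\infty\times B)=E^*(B)[[\xi]].
\]
The class $c_1(\chi)$ is nilpotent on $B$. So a power of $[a](\xi)$ kills
$\mu^*\alpha$.

But $[a](\xi)$ acts injectively on $E^*(B)[[\xi]]$. For $K(h)$, it is a nonzero
series over a graded field. For $MU$, it is a nonzero series over each of the
domains in (L2), since there the characteristic is zero or the formal group law
has finite height. Hence $\mu^*\alpha=0$ in $E^*(B)[[\xi]]$. Setting $\xi=0$ gives
$\alpha|_B=0$. As $B$ is arbitrary, $\alpha=0$ by (L1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Consider the morphisms of pro-abelian groups
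\[
 \cl^d\colon\{\Omega^d(\cX_i)\}\to\{MU^{2d}(\cX_i)\},
\]
and put
\[
 C^d(\cX)=\ker\cl^d\oplus\operatorname{coker}\cl^d
 \oplus\{MU^{2d+1}(\cX_i)\}\oplus\{K(h)^{2d+1}(\cX_i)\}.
\]
The ring $\Omega^*(\cX)$ acts naturally on $C(\cX)$. We check that $C$ is a defect.
Condition (D1) holds for each theory, compatibly with $\cl$. Condition (D2) holds
because $BT$ is approximated by products of projective spaces.

For (D3), let $\cZ$ have codimension $c$ and satisfy $C(\cZ)=0$. Its odd groups
vanish, so there are exact sequences
\[
 0\to\mathbf E^{2d-1}(\cX)\to\mathbf E^{2d-1}(\cU)\to\mathbf E^{2d-2c}(\cZ)
 \xrightarrow{\ \iota_*\ }\mathbf E^{2d}(\cX)\to\mathbf E^{2d}(\cU)\to0 .
\]
In case (a), $\iota_*$ is a monomorphism because $\mathbf E^{2d-1}(\cU)=0$. In case
(b), $\iota^*\iota_*$ is multiplication by the Euler class of the normal bundle,
so $\iota_*$ is a monomorphism by Lemma~\ref{lem:euler}.

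In both cases the odd groups of $\cX$ and $\cU$ agree, and the even groups form a
short exact sequence. Map the right exact localization sequence for $\Omega^*$ to
the short exact sequence for $MU$. The map on $\cZ$ is an isomorphism. By the
snake lemma, $\cl^d$ has the same kernel and cokernel on $\cX$ as on $\cU$. This
proves (D3).

Theorem~\ref{thm:vanish} now gives $C(BG)=0$. Taking inverse limits and using (L1)
proves (1) and (2).

For (3), write $B_i=(BG)_i$. We have
\[
 \CH^d(B_i)=\operatorname{coker}\Bigl(\,\bigoplus_{j>0}\LL^{-j}\otimes
 \Omega^{d+j}(B_i)\to\Omega^d(B_i)\Bigr),
\]
and the same formula with $MU$ computes $(MU^*(B_i)\otimes_{MU^*}\Z)^{2d}$. For
fixed $i$, only finitely many summands are nonzero in either formula. So the
degreewise pro-isomorphisms $\cl$ induce a pro-isomorphism on the direct sums, and
hence on the cokernels. Therefore
\[
 \CH^dBG\ \cong\ \varprojlim_i\bigl(MU^*(B_i)\otimes_{MU^*}\Z\bigr)^{2d}.
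\]
The corresponding limits in odd degrees vanish. These limits are the graded pieces
of $MU^*(BG)\widehat\otimes_{MU^*}\Z$, by \cite[proof of Theorem~2.1]{T1}. The
isomorphism is Totaro's map, since both send a subvariety to the class of a
resolution of singularities.
\end{proof}

\subsection{Finiteness and motives}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(1) Let $C^d(\cX)$ be the group $\CH^d(\cX)$, viewed in the Serre quotient of the
category of abelian groups by the finitely generated ones. Conditions (D1) and
(D2) are standard \cite{EG}. For (D3), the map $\CH^d\cX\to\CH^d\cU$ is surjective,
and its kernel is finitely generated when $C(\cZ)=0$. So $C$ is a defect, and
every $\CH^dBG$ is finitely generated.

By \cite[\S14]{T1}, we have $\CH^*BG/(c_1,\dots,c_r)=\CH^*(\GL_r/G)$. This ring
vanishes in degrees above $\dim\GL_r/G$, so it is a finitely generated abelian
group. Homogeneous lifts of its generators generate $\CH^*BG$ over
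$\Z[c_1,\dots,c_r]$.

(2) Since $e$ is inverted, we may assume that $k$ is perfect. Let $DM$ be
Voevodsky's big category of motives with coefficients in $\Z[1/e]$. Let $DMT$ be
the localizing subcategory generated by the Tate motives; its objects are the
mixed Tate motives. The motive $M(\cX)=\operatorname{hocolim}M(\cX_i)$ is
functorial in $\cX$. It satisfies homotopy invariance and the projective bundle
formula, and it has Gysin triangles
\[
 M(\cU)\to M(\cX)\to M(\cZ)(c)[2c]\to M(\cU)[1];
\]
see \cite[\S4.2]{MV} and \cite[\S2]{HP}. A class in $\CH^j(\cX)$ acts, through the
diagonal, as a morphism $M(\cX)\to M(\cX)(j)[2j]$.

Let $C^d(\cX)=M(\cX)(-d)[-2d]$, viewed in the opposite of the Verdier quotient
$DM/DMT$. The properties just listed give (D1) and (D3). Condition (D2) holds
because $M(BT)$ is a sum of Tate motives. So $C$ is a defect, and $M(BG)\in DMT$.

The map $\GL_r/G\to BG$ is the bundle of bases of a vector bundle. It is a
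composite of maps, each of which is the complement of a subbundle in a vector
bundle. The Gysin triangles therefore give $M(\GL_r/G)\in DMT$. This motive is
compact, so it lies in the thick subcategory generated by the Tate motives. By
duality, the compactly supported motive $M^c(\GL_r/G)$ is mixed Tate as well.

The variety $(BG)_i=U_i/G$ maps to the Grassmannian $U_i/\GL_r$. Over each Schubert
cell it is the product of the cell with $\GL_r/G$. Hence $M^c((BG)_i)$ is mixed
Tate. A scheme with this property satisfies the motivic K\"unneth property, and in
particular the K\"unneth formula for Chow groups \cite[Theorem~7.2]{T3}. Letting
$i$ grow proves (2).

(3) Apply (2) to the nonempty open subsets of a variety $Y$ and pass to the limit.
This proves that base change to $k(Y)$ is an isomorphism after inverting $e$. A
further limit handles any $K/k$. The torsion index of $\Spin(n)$ is a power of $2$.
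So after inverting $2$, its Chow ring over any field is the ring of Weyl
invariants \cite[Theorem~1.3]{T2}, and base change is again an isomorphism. Since
$e$ is odd, (3) follows.
\end{proof}

\section{A chain lemma and the proof of Theorem \ref{thm:C}}

A field is \emph{$\ell$-special} if the degree of each of its finite extensions is
a power of $\ell$. Every field has an $\ell$-special algebraic extension that is a
union of finite extensions of degree prime to $\ell$ \cite[\S101]{EKM}.

\subsection{The chain lemma}
Return to the notation of Section~\ref{sec:frames}, with $m\ge1$. Put
$Y=\GL(D)/H'$, and write $\pi\colon X\to Y$ for the projection. The representation
$W$ defines a vector bundle on $Y$, and $X$ is open in its projective bundle
$P\to Y$. For a frame $(L_u)$ over $K$, the fibre of $P$ through it is the
projective space of $K[L_v]L_w$. Its intersection with $X$ consists of the
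invertible elements. The algebra $K[L_v]$ has the form $K[t]/(t^p-a)$ with
$a\in K^\times$, so it is either a field or split.

A \emph{move} on frames over $K$ is either a relabelling by $\Sp(V)$, or the passage
to another $K$-point of the same fibre of $\pi$. Concretely, a frame writes a
matrix algebra as a tensor product of symbol algebras $(a_i,b_i)_\zeta$. A move of
the second kind multiplies $b_1$ by a norm from $K[t]/(t^p-a_1)$.

\begin{theorem}[Chain lemma]\label{thm:chain}
Over a $p$-special field $K\supset k$, every frame can be transformed by finitely
many moves into a frame for which $K[L_v]$ is split.
\end{theorem}

\begin{proof}
Work over $K$, and write $\Ch=\CH/p$. Let $\mathcal F\subset X(K)$ be an equivalence
class under moves. Suppose, for a contradiction, that $K[L_v]$ is a field for every
frame in $\mathcal F$.

A \emph{test pair} $(Z,f)$ is a smooth quasi-projective variety $Z$ with a morphism
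$f\colon Z\to X$, such that:
\begin{itemize}
\item $f(Z(K))\subset\mathcal F$;
\item every rationally trivial zero-cycle on $Z$ has degree divisible by $p$.
\end{itemize}
A test pair has a degree map $\deg_Z\colon\Ch(Z)\to\F_p$, defined to be zero on
cycles of positive dimension. Map $S$ to $\Ch(X)$ by $u\mapsto c_1(L_u)$, and put
\[
 I=\{s\in S:\ \deg_Z(f^*s\cdot\alpha)=0
 \text{ for all test pairs $(Z,f)$ and all }\alpha\in\Ch(Z)\}.
\]
This is a homogeneous ideal, stable under $\Sp(V)$. It is proper, because a point
of $\mathcal F$ is a test pair. On $X$ the bundle $D$ is trivial, so
$L_u^{\oplus N}$ is trivial by \eqref{eq:bundles}. Hence $u^N\in I$ for all $u$. We
shall show that $I$ is generated by $\tau_v$-invariants, which contradicts
Lemma~\ref{lem:key}.

Given a test pair $(Z,f)$, form the projective bundle
$\rho\colon P_Z=Z\times_YP\to Z$ and its open subset $Z'=Z\times_YX$. Let
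$f'\colon Z'\to X$ be the second projection. We claim that $(Z',f')$ is a test pair.

The inclusion $f'(Z'(K))\subset\mathcal F$ follows from the definition of a move. A
$K$-point of $P_Z$ is a line in $K[L_v]L_w$, for some frame in $\mathcal F$. Since
$K[L_v]$ is a field, this line is spanned by an invertible element. So
$P_Z\smallsetminus Z'$ has no $K$-points. As $K$ is $p$-special, all its closed
points have degree divisible by $p$. By the localization sequence,
$\deg_Z\circ\rho_*$ factors through $\Ch(Z')$. This proves the claim, and gives
\begin{equation}\label{eq:deg}
 \deg_{Z'}(\beta|_{Z'})=\deg_Z(\rho_*\beta)\qquad(\beta\in\Ch(P_Z)).
\end{equation}

Let $S'\subset S$ be the subring generated by $\prod_j(w+jv)$, $v$, and the
$v_i,w_i$ with $i\ge2$. Its elements are $\tau_v$-invariant. By \eqref{eq:W} and the
sentence after it, their classes on $X$ are pulled back from $Y$. Write an element
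$s\in I$ as $s=\sum_{j=0}^as_jw^j$, with $s_j\in S'$ and $a\le p-1$. For
$\alpha\in\Ch(Z)$, put
\[
 \beta=\Bigl(\,\sum_{j=0}^a\rho^*f^*s_j\cdot\xi^j\Bigr)\,\xi^{p-1-a}\,\rho^*\alpha,
 \qquad \xi=c_1(\mathcal O(-1)).
\]
The sum in parentheses restricts to $f'^*s$ on $Z'$. So the left side of
\eqref{eq:deg} is zero. We have $\rho_*\xi^j=0$ for $j<p-1$ and
$\rho_*\xi^{p-1}=\pm1$. So the right side is $\pm\deg_Z(f^*s_a\cdot\alpha)$.

Thus $s_a\in I$. Subtracting $s_aw^a$ and repeating, we find that all the $s_j$ lie
in $I$. Hence $I$ is generated by elements of $S'$, as required.
\end{proof}

\subsection{Parametrizing torsors}
Call a $K$-point of a stack $\cX$ \emph{parametrized} if it factors, up to
isomorphism, as $\Spec K\to R\to\cX$, where $R$ is open in an affine space over $k$.
Images and products of parametrized points are parametrized. We also have:
\begin{enumerate}
\item[$(*)$] Let $\cX'$ be open in a vector bundle or a projective bundle over
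$\cX$. A $K$-point of $\cX'$ is parametrized if its image in $\cX$ is.
\end{enumerate}
To see this, pull the bundle back to $R$ and shrink $R$ around the given point until
the bundle is trivial. In the projective case, also choose an affine chart
containing the point.

\begin{proposition}\label{prop:param}
If $G$ is admissible and $K\supset k$ is $\ell$-special, then every $K$-point of $BG$
is parametrized.
\end{proposition}

\begin{proof}
By $(*)$, the assertion passes from a group to the kernel of a surjective character.
It holds for $\Gm$ by Hilbert's Theorem~90, and it is compatible with products. So it
holds for diagonalizable groups, and it remains to treat $H_m$ and $\Gamma^+(n)$.

For $H_m$ we use induction on $m$. Every $K$-point of $BH_m=[X/\GL(D)]$ comes from a
frame. Moves do not affect whether this point is parametrized. Indeed, relabelling is
an automorphism of $BH_m$. A move of the second kind preserves the image in $BH'$, so
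$(*)$ applies.

We may therefore assume that $K[L_v]$ is split. For $\ell=p$ this follows from
Theorem~\ref{thm:chain}, and for $\ell\ne p$ it is automatic. Now $\Spec K[L_v]$ is
the twist, by our torsor, of
\[
 \Spec k[z_1]=H_m/(\langle z_1\rangle\times H_{m-1}).
\]
So the torsor is induced from $\mu_p\times H_{m-1}$, and the induction hypothesis
applies.

For $\Gamma^+(n)$ we may assume $n\ge3$. By Section~\ref{sec:spin}, for $a\le n-2$ the
stack $BG_{a+1,n}$ is open and fibrewise dense in a projective bundle over
$BG_{a,n}$. The field $K$ is infinite. Hence every $K$-point of
$B\Gamma^+(n)=BG_{0,n}$ lifts to $BG_{n-1,n}$. It is then parametrized, by
\eqref{eq:diag} and the case of $H_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Put $Z=\GL_r/G$. It is open in a vector bundle over $BG$, because $\GL_r$ is open in
the space of matrices. Let $K$ be an $\ell$-special extension of $k(Z)$ that is a
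union of finite extensions of degree prime to $\ell$. By
Proposition~\ref{prop:param} and $(*)$, the point $\Spec K\to Z$ factors through an
open subset $R$ of an affine space.

Thus $R\to Z$ is dominant, and its generic fibre has a closed point of degree prime to
$\ell$. This fibre is regular and integral. For a regular scheme of finite type over a
field, the greatest common divisor of the degrees of closed points is unchanged on
passing to a dense open subset \cite[\S6]{GLL}. So every nonempty open subset of the
generic fibre has a closed point of degree prime to $\ell$.
\end{proof}

\end{document}
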